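\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\ph}{ph}

\begin{document}

\title[Higher Teichm\"uller spaces in any cobordism class]{Manifolds with a higher Teichm\"uller space in any cobordism class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beyrer and Kassel proved that the $\HH^{p,q}$-convex cocompact representations of the fundamental group of a closed aspherical $p$-manifold fill connected components of the representation variety. Few manifolds are known to have such representations. We show by iterated bending that every closed oriented smooth $p$-manifold, $p\geq2$, receives a stably tangential map of degree one from a manifold which has them. In particular, these higher Teichm\"uller spaces occur in every oriented cobordism class.
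\end{abstract}

\maketitle

\section{Introduction}

The Teichm\"uller space of a closed surface is a connected component of a space of representations, and all of its points are discrete and faithful. Components with this property for Lie groups of higher rank are called \textit{higher Teichm\"uller spaces}. Wienhard's survey \cite{Wienhard} raises the problem of finding them for manifolds of dimension greater than two.

The main source of examples is the pseudo-hyperbolic space $\HH^{p,q}$, whose isometry group is $\PO(p,q+1)$. If $M$ is a closed aspherical manifold of dimension exactly $p$, then the $\HH^{p,q}$-convex cocompact representations of $\pi_1M$ form a union of connected components. This was proved by Barbot for $q=1$ \cite{Barbot} and by Beyrer and Kassel in general \cite{BK}. The union may be empty, so one wants to know which manifolds $M$ occur.

Hyperbolic manifolds occur. So do the other compact locally symmetric spaces of rank one, through their actions on trace-free Hermitian matrices. Lee and Marquis found Coxeter group examples which are not lattices for $4\leq p\leq8$ \cite{LM}, and Monclair, Schlenker, and Tholozan showed that Gromov--Thurston manifolds occur in every dimension $p\geq4$ \cite{MST}. In each of these families, either the rational Pontryagin classes vanish or the Pontryagin numbers are proportional to those of a projective space. In the opposite direction, Seppi, Smith, and Toulisse found an obstruction: $M$ must be homotopy equivalent to a \textit{smooth} closed manifold \cite{SST}.

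This leaves open whether anything besides smoothness restricts the characteristic classes, or the cobordism class, of such a manifold. We show that nothing does.

\begin{maintheorem}
Let $N$ be a closed connected oriented smooth manifold of dimension $p\geq2$. There are a closed connected oriented smooth aspherical $p$-manifold $M$ with Gromov hyperbolic fundamental group, an integer $q\geq1$, and a connected component $\mathcal T$ of $\Hom(\pi_1M,\PO(p,q+1))$ such that:
\begin{enumerate}
\item there is a map $f:M\to N$ of degree one with $f^*TN$ stably isomorphic to $TM$;
\item every representation in $\mathcal T$ is $\HH^{p,q}$-convex cocompact, and hence discrete and faithful;
\item $\mathcal T$ contains uncountably many pairwise non-conjugate representations whose Zariski closure contains $\PO_0(p,q+1)$.
\end{enumerate}
\end{maintheorem}

By (1), the manifolds $M$ and $N$ have the same Pontryagin and Stiefel--Whitney numbers, so they are oriented cobordant. Moreover, the cohomology ring of $N$ embeds in that of $M$.

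The manifold $M$ is a strict hyperbolization in the sense of Charney and Davis \cite{CD}, and the theorem is a pseudo-Riemannian counterpart of Ontaneda's Riemannian hyperbolization \cite{Ontaneda}. Strict hyperbolizations were already known to give groups with Anosov representations \cite{LR,DFWZ}. Those results do not control the signature of an invariant form, and the theorem of Beyrer and Kassel needs exactly $p$ positive directions.

Our method comes from Bobb's construction of convex projective cusps \cite{Bobb}. His observation is that one may bend along many intersecting hypersurfaces at once if they are orthogonal, because the bending matrices then commute. We create orthogonality by adding negative directions. We then bend through a quarter turn along all the hypersurfaces. At that angle the representation becomes reducible, and the surplus positive directions split off.

\section{Background}

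\subsection{Flat bundles and pseudo-hyperbolic space}

A \textit{quadratic space} is a finite-dimensional real vector space with a non-degenerate symmetric form $\langle\cdot,\cdot\rangle$. Its \textit{index} is the dimension of a maximal positive definite subspace, so $\R^{a,b}$ has index $a$. A \textit{flat bundle} will always be a flat bundle of quadratic spaces with parallel form. A flat bundle $E$ has a maximal positive subbundle $E^+$, which is unique up to isomorphism and is usually not flat. We write $\sim$ for stable isomorphism of vector bundles.

Let $\widehat\HH^{p,q}=\{x\in\R^{p,q+1}\mid\langle x,x\rangle=-1\}$ and $\HH^{p,q}=\widehat\HH^{p,q}/\pm1$. A representation into $\PO(p,q+1)$ is \textit{$\HH^{p,q}$-convex cocompact} if it gives a properly discontinuous cocompact action on a closed properly convex subset of $\HH^{p,q}$, with non-empty interior, whose ideal boundary contains no segment \cite{DGK}.

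\begin{theorem}[Beyrer--Kassel \cite{BK}]\label{thm:BK}
Let $p\geq2$ and $q\geq1$, and let $\Gamma$ be the fundamental group of a closed aspherical $p$-manifold.
\begin{enumerate}
\item The $\HH^{p,q}$-convex cocompact representations form a union of connected components of $\Hom(\Gamma,\PO(p,q+1))$.
\item If $\Gamma$ is Gromov hyperbolic and acts through $\rho$ properly discontinuously and cocompactly on a complete connected spacelike $p$-submanifold of $\HH^{p,q}$, then $\rho$ is $\HH^{p,q}$-convex cocompact.
\end{enumerate}
\end{theorem}

Our submanifolds will have creases. Call a continuous map $s$ from a topological $p$-manifold to $\widehat\HH^{p,q}$ \textit{spacelike} if every point has a neighborhood on which $s$ is injective and
\begin{equation}\label{eq:spacelike}
\langle s(x)-s(y),s(x)-s(y)\rangle\geq c\,\|s(x)-s(y)\|^2
\end{equation}
for some $c>0$. Here $\|\cdot\|$ is any Euclidean norm.

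\begin{lemma}[Smoothing]\label{lem:smooth}
Let $M$ be a closed connected topological $p$-manifold, and let $E$ be a flat $\R^{p,q+1}$-bundle on $M$ with holonomy $\rho$. Suppose there is a $\rho$-equivariant spacelike map $s:\widetilde M\to\widehat\HH^{p,q}$. Then $M$ has a smooth structure with $TM\cong E^+$, and $\pi_1M$ acts through $\rho$ properly discontinuously and cocompactly on a complete connected smooth spacelike $p$-submanifold of $\HH^{p,q}$.
\end{lemma}

\begin{proof}
Let $z:\widetilde M\to\R^p$ be the positive component of $s$. By \eqref{eq:spacelike} and invariance of domain, $z$ is a local homeomorphism, and $s$ is locally the graph of a strict contraction. The length metric induced by $\langle\cdot,\cdot\rangle$ is complete, since $M$ is compact, and $z$ does not decrease lengths. So $z$ is a covering, hence a homeomorphism. Thus $s$ is an embedding onto the graph of a map $\psi:\R^p\to\R^{q+1}$ with $|\psi|^2=1+|z|^2$.

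Take a cutoff function $\chi$ whose compact support is disjoint from its translates, and a mollifier $\mu_\epsilon$. Set $\psi_\epsilon=\psi+\chi\cdot(\psi*\mu_\epsilon-\psi)$. Near the support of $\chi$ we have $\|d\psi\|\leq\lambda<1$, and so $\|d\psi_\epsilon\|\leq\lambda+o(1)$. The form $\psi\cdot d\psi=z\cdot dz$ is continuous, so $\psi_\epsilon\cdot d\psi_\epsilon$ converges to it in $L^\infty$. Hence the factor $\sqrt{1+|z|^2}/|\psi_\epsilon|$ tends to $1$ in the Lipschitz norm. For small $\epsilon$, multiplying $\psi_\epsilon$ by this factor gives a spacelike graph in $\widehat\HH^{p,q}$. It is smooth on the interior of $\{\chi=1\}$ and wherever $\psi$ was smooth.

Make this change equivariantly. By the first paragraph the result is again a graph, so we may repeat the process. After finitely many steps the graph is smooth. Its tangent bundle descends to a maximal positive subbundle of $E$. Distinct points of the graph have positive difference, so they are not antipodal, and the graph embeds in $\HH^{p,q}$.
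\end{proof}

\subsection{Separability}

Cocompact arithmetic hyperbolic lattices of simplest type are virtually fundamental groups of compact special cube complexes \cite{BHW,HW}. We use their separability properties in the following form.

\begin{theorem}[Haglund--Wise, Theorem 4.25 \cite{HW}; see also \cite{Shepherd}]\label{thm:HW}
Let $\mathcal B_i\to\mathcal C$, $i=1,\dots,D$, be based local isometries of compact connected virtually special cube complexes, with $\pi_1\mathcal C$ hyperbolic. There is a based finite cover of $\mathcal C$ in which the based elevations of the $\mathcal B_i$ are embedded, and every non-empty subfamily of them has connected intersection.
\end{theorem}

\section{Spacelike fans}

This section describes the local models. The two-dimensional ones are the cones over spacelike polygons used in \cite{MST}.

All simplicial complexes are finite and include the empty simplex. The cone $C(L)$ on a complex $L$ is the set of non-negative vectors $x=(x_a)$, indexed by the vertices, whose support is a simplex. Vectors $u_a$ in a quadratic space $E$ define a map $u(x)=\sum x_au_a$ on $C(L)$. We call the family $(u_a)$ \textit{positive} if its Gram matrix on each simplex is positive definite. For a simplex $\tau$, let $\tau^\perp$ be the orthogonal complement of $\{u_a\mid a\in\tau\}$.

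\begin{definition}
A positive family is a \textit{spacelike fan} if $C(L)\to E/E^-$ is a homeomorphism for every maximal negative subspace $E^-$. It is a \textit{right-angled fan} if, in addition, $L$ is flag and the vectors of each simplex are orthonormal.
\end{definition}

\begin{lemma}\label{lem:link}
Let $(u_a)$ be positive. Suppose that, for some $E^-$, the map $C(L)\to E/E^-$ is a local homeomorphism at a point with support $\tau$. Then the projections to $\tau^\perp$ of the vectors of $\lk\tau$ form a spacelike fan in $\tau^\perp$.
\end{lemma}

\begin{proof}
Near that point, $u$ is a translate of a homogeneous map $T:\R^\tau\times C(\lk\tau)\to E$. So $T$ induces a homeomorphism onto $E/E^-$, and its image is the graph of a piecewise linear map $(E^-)^\perp\to E^-$. By positivity each linear piece is a strict contraction, so the whole map is one. The difference of two distinct points in the image of $T$ is therefore a positive vector.

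It follows that $T$ is injective modulo any other maximal negative subspace. By homogeneity and invariance of domain, it is a homeomorphism onto the quotient. Take that subspace inside $\tau^\perp$, and divide by the span of $\tau$.
\end{proof}

Taking $\tau=\emptyset$ shows that one $E^-$ suffices in the definition. It follows that links of right-angled fans are right-angled fans, as is the join of two right-angled fans in the orthogonal sum of their spaces.

We will make any positive family orthonormal by subdividing and adding negative directions. A \textit{trisection} of an edge $ab$ consists of two successive stellar subdivisions which replace it by a path $a,b',a',b$. The new points need not be evenly spaced. Sending $a'$ to $a$ and $b'$ to $b$ defines a simplicial map back to the original complex. We call it the \textit{fold}. It is injective on every simplex.

\begin{theorem}[Zalgaller \cite{Zalgaller}, Krat \cite{Krat}; see \cite{Minemyer}]\label{thm:Krat}
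A compact piecewise Euclidean polyhedron admits a continuous map to a Euclidean space which is an affine isometry on each simplex of some subdivision.
\end{theorem}

\begin{lemma}[Making right angles]\label{lem:right}
Let $g:C(L)\to\R$ restrict to a positive definite quadratic form on the cone of each simplex. There are a flag complex $L'$ obtained from $L$ by trisections, a number $\epsilon>0$, and a map $w:C(L')\to\R^Q$, linear on each cone, such that
$$g-|w|^2=\epsilon\sum_{a}x_a^2$$
in the coordinates of $C(L')=C(L)$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $g_0=g-\delta\sum x_a^2$, written in the coordinates of $L$, is still positive definite on each cone. Apply Theorem \ref{thm:Krat} to the polyhedron $\{\sum x_a\leq1\}\subset C(L)$ with the metric $g_0$, sending the apex to $0$. Near the apex the resulting map is homogeneous. It extends to a homogeneous piecewise linear map $w_0$ on $C(L)$ with $|w_0|^2=g_0$.

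Choose finitely many linear forms in the $x_a$ so that $w_0$ is linear on every cone which they cut out of a cone of $L$. Include all the forms $x_a-x_b$. We first arrange that none of these forms takes both signs on a simplex. This property survives subdivision, so we may treat one form $\ell$ at a time.

Fix a vertex $b$ with $\ell(b)<0$. For each neighbor $a$ with $\ell(a)>0$, trisect $ab$, placing $a'$ at the zero of $\ell$. This lowers the number of positive neighbors of $b$ and creates no negative vertex. It gives no positive neighbor to a negative vertex which had none, because every old neighbor of $b'$ other than $a$ is adjacent to $a$. Treating the negative vertices in turn, we finish in finitely many steps. Let $L'$ be the final complex. Then $w_0$ is linear on its cones.

Next we show that $L'$ is flag. Because of the forms $x_a-x_b$, adjacent vertices of $L'$ have nested supports in $L$. So each clique of $L'$ lies in one simplex $\sigma$ of $L$. The restriction of $L'$ to $\sigma$ comes from a simplex by stellar subdivisions of edges, and these preserve flagness. Hence the clique spans a simplex.

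Finally, consider the functions which are linear on the cones of $L'$. Let $U$ consist of those $f$ for which $g-\eta f^2$ is a sum of squares of such functions for some $\eta>0$. Averaging, together with the identity $2f^2+2h^2=(f+h)^2+(f-h)^2$, shows that $U$ is a vector space. Since $g=|w_0|^2+\delta\sum x_a^2$, it contains the coordinates of $L$. Also, if $f\in U$ and $|f|$ is linear on the cones of $L'$, then $|f|\in U$.

Now follow the edge subdivisions leading from $L$ to $L'$. When the vertex $\alpha a+\beta b$ is inserted, its coordinate is
$$\min\left(\frac{x_a}\alpha,\frac{x_b}\beta\right)=\frac12\left(\frac{x_a}\alpha+\frac{x_b}\beta-\left|\frac{x_a}\alpha-\frac{x_b}\beta\right|\right).$$
The other new coordinates are linear combinations of this one and the old ones. By induction $U$ contains every coordinate of $L'$. Averaging over these coordinates gives $\epsilon$ and $w$.
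\end{proof}

Given a positive family, apply the lemma to $g=\langle u,u\rangle$ and put
\begin{equation}\label{eq:new}
u'_a=\epsilon^{-1/2}\big(u(a),w(a)\big)\in E\oplus\R^{0,Q}.
\end{equation}
These vectors are orthonormal on each simplex of $L'$. Modulo $E^-\oplus\R^{0,Q}$, the map $u'$ is a multiple of $u$. In particular, a spacelike fan becomes a right-angled fan of the same index.

\section{Iterated bending}

To bend a flat bundle along a hypersurface is to cut it there and reglue by a parallel automorphism \cite{JM}. The first paragraph of the next proof is the iterated bending of \cite[Section 4]{Bobb}, written in terms of transition functions.

Let $G$ be a flat bundle over a compact polyhedron $Z$, and let $t_1,\dots,t_k:Z\to[0,1]$ be continuous. Suppose that $u_i$ is a parallel section over $\{t_i<1\}$ and that $v_i$ is a parallel section over $\{t_i>0\}$. Suppose also that, at each point, those of the $2k$ sections which are defined are positive and orthonormal. The open sets
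$$U_I=\{t_i>0\text{ for }i\in I,\quad t_i<1\text{ for }i\notin I\},\qquad I\subset\{1,\dots,k\},$$
cover $Z$. Over $U_I$ define the flat subbundle
$$G_I=\big(\{v_i\mid i\in I\}\cup\{u_i\mid i\notin I\}\big)^\perp.$$
For $i\notin I$, identify $G_I$ with $G_{I\cup\{i\}}$ on the overlap by sending $v_i$ to $-u_i$ and fixing $\{u_i,v_i\}^\perp$.

\begin{lemma}[Bending through a quarter turn]\label{lem:bend}
These identifications glue the $G_I$ to a flat bundle $G'$. There is an isomorphism $G'\oplus\R^{k,0}\cong G$ which preserves the forms, though not necessarily the connections. In particular, the index of $G'$ is $k$ less than that of $G$, and $(G')^+\sim G^+$.
\end{lemma}

\begin{proof}
Over $\{0<t_i<1\}$, let $R_i(\theta)$ be the rotation through $\theta$, from $u_i$ towards $v_i$, in the plane which they span. It is a parallel isometry. The planes are pairwise orthogonal, so these rotations commute. Therefore the maps
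$$\prod_{i\in J\setminus I}R_i(\theta)\prod_{i\in I\setminus J}R_i(-\theta),$$
from $G|_{U_I}$ to $G|_{U_J}$, satisfy the cocycle condition. They define a continuous family of flat bundles $G^\theta$ with $G^0=G$. By homotopy invariance, these are all isomorphic as bundles of quadratic spaces.

The rotation $R_i(\pi/2)$ sends $u_i$ to $v_i$ and $v_i$ to $-u_i$, and it fixes the other sections. So in $G^{\pi/2}$, the section $u_i$ in the charts with $i\notin I$ and the section $v_i$ in the charts with $i\in I$ form one global parallel section. These $k$ sections are orthonormal, and their orthogonal complement is $G'$.
\end{proof}

\section{Flat bundles with prescribed positive part}

We need a flat bundle from which to start bending. At this stage its index may be large.

Let $\mathsf O=\bigcup_m\mathrm O(m,m)$, and let $\mathsf O^\delta$ be the same group made discrete. The positive and negative subbundles give an equivalence $B\mathsf O\simeq BO\times BO$. Let $\mathcal K$ be Quillen's plus construction on $B\mathsf O^\delta$. The map $B\mathsf O^\delta\to\mathcal K$ has acyclic homotopy fiber, and orthogonal sum makes $\mathcal K\to B\mathsf O$ a map of infinite loop spaces.

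\begin{theorem}[Karoubi \cite{Karoubi}, using Suslin \cite{Suslin}]\label{thm:Karoubi}
The algebraic and topological Hermitian $K$-theories of $\R$ agree with finite coefficients. That is, the homotopy fiber $\Phi$ of $\mathcal K\to B\mathsf O$ is connected and its homotopy groups are rational vector spaces.
\end{theorem}

\begin{lemma}\label{lem:flat}
Let $N$ be a closed connected oriented smooth $p$-manifold, $p\geq2$. There are a manifold $N_1$ of the same kind, a map $f_1:N_1\to N$ of degree one, and a flat bundle $E_0$ on $N_1$ with $E_0^+\sim TN_1\sim f_1^*TN$.
\end{lemma}

\begin{proof}
The obstruction to lifting a map from $B\mathsf O$ to $\mathcal K$ is an infinite loop map $B\mathsf O\to B\Phi$. Its target is a product of rational Eilenberg--MacLane spaces, so it is given by primitive cohomology classes. These have the form
$$\ph_k(E^+)\,a_k+\ph_k(E^-)\,b_k,\qquad a_k,b_k\in\pi_{4k}B\Phi,$$
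where $\ph_k$ is the degree $4k$ part of the Chern character of the complexification. They vanish on flat bundles.

We test them on bundles of the kind used by Lusztig \cite{Lusztig}. Lift a Fuchsian representation of a closed surface $S$ to $\mathrm{SL}(2,\R)$. This gives a symplectic plane bundle $H$ with a flat connection, a compatible complex structure $J$, and Euler class $x\neq0$. Over the product of $2k$ copies of $S$, the external tensor power $E$ of $H$ has a parallel symmetric form. The eigenbundles of $J^{\otimes2k}$ are $E^+$ and $E^-$. Hence
$$\ph(E^+)+\ph(E^-)=2^{2k},\qquad \ph(E^+)-\ph(E^-)=\pm2^{2k}x_1\cdots x_{2k}.$$
So $\ph_k(E^+)=-\ph_k(E^-)\neq0$, which forces $a_k=b_k$.

Consequently the map $N\to BO\times BO$ classifying the tangent bundle and the stable normal bundle lifts to $\mathcal K$. Let $Z\to N$ be the homotopy pullback of $B\mathsf O^\delta\to\mathcal K$. Its fiber is acyclic, so it induces an equivalence on the Thom spectra of the stable normal bundle of $N$. By the Pontryagin--Thom construction, the identity of $N$ is normally bordant to a map $f_1:N_1\to N$ which factors through $Z$. Since $Z$ is connected, we may make $N_1$ connected by taking connected sums. The map $N_1\to Z\to B\mathsf O^\delta$ factors through some $B\mathrm O(m,m)^\delta$, and this defines $E_0$.
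\end{proof}

\section{Spacelike cubical manifolds}

\begin{definition}
A \textit{spacelike cubical $p$-manifold} is a connected subcomplex $Y$ of a cube $[0,1]^D$, together with a flat bundle $E_Y$ of index $p$ and parallel sections $e_i$ over the sets $\{0<y_i<1\}$, subject to the following condition. At each vertex $y$, assign to the edge in direction $i$ the vector $e_i$ if $y_i=0$, and $-e_i$ if $y_i=1$. These \textit{outgoing vectors} must form a right-angled fan on the link of $y$.
\end{definition}

Here and below, $e_i$ is extended to the union of the closed cubes having direction $i$. Such a complex $Y$ is a closed piecewise linear $p$-manifold.

\begin{theorem}\label{thm:cubical}
Let $N$ be a closed connected oriented smooth $p$-manifold, and let $E_0$ be a flat bundle on $N$ with $E_0^+\sim TN$. There are an oriented spacelike cubical $p$-manifold $Y$ and a map $f_2:Y\to N$ of degree one with $E_Y^+\sim f_2^*TN$.
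\end{theorem}

The proof occupies this section. We put a right-angled structure of large index on a thickening of $N$, and then bend to remove the extra directions.

\subsection{A thickening of $N$}

Embed $N$ in the unit sphere of $\R^{m,0}$, with normal bundle $\nu$ in that sphere. For large $m$ the bundle $\nu\oplus E_0^+$ is trivial. Let $\eta_1,\dots,\eta_r$ be a smooth frame for it. The flat bundle $E=\R^{m,0}\oplus E_0$ has index $p+r+1$. Pull it back to $N\times\R^r$ and consider the section
$$s(x,z)=x+\sum_jz_j\eta_j(x).$$
Along $z=0$, the derivative of $(\lambda,x,z)\mapsto\lambda s(x,z)$ for $\lambda>0$ is an isomorphism onto the maximal positive subspace $\R^{m,0}\oplus E_0^+$. So for some small cube $B\subset\R^r$ about $0$, it is an isomorphism onto a maximal positive subspace at all points over $N\times B$.

Triangulate $N$ smoothly, and let $V$ be a linear triangulation of the polyhedron $N\times B$. For a vertex $b$, let $u_b$ be the parallel extension of $s(b)$ over the star of $b$. Choose $V$ with small mesh and thickness bounded below. Then the secant map $\sum x_bu_b$ is $C^1$-close to $s$ on each simplex \cite[\S9]{Munkres}, so the family $(u_b)$ is positive.

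On each of finitely many trivializing patches covering $N\times B$, the section $s$ induces an embedding into the sphere of rays of $E/E^-$. Embeddings are stable under such approximations \cite[Theorem 8.8]{Munkres}. Hence $C(V)\to E/E^-$ is a local homeomorphism over the interior of $N\times B$.

The function $\langle u,u\rangle$ is globally defined on $C(V)$. Apply Lemma \ref{lem:right} and formula \eqref{eq:new}, adding a trivial negative summand to $E$, and keep the names $V$, $E$, and $u_b$. By Lemma \ref{lem:link},
\begin{equation}\label{eq:V}
\text{$(u_b)_{b\in\lk\tau}$ is a right-angled fan in $\tau^\perp$ for each interior simplex $\tau$ of $V$.}
\end{equation}

\subsection{A polytope containing $N$}

Let $\V$ be the vertex set of $V$, and view $V$ as a subcomplex of the simplex $\Delta$ on $\V$. The projection $z:N\times B\to B$ is affine on each simplex of $V$, so it extends affinely to $\Delta$. Choose $z_0$ in the interior of $B$, outside the affine span of any $r$ of the points $z(b)$. The affine subspace $\{z=z_0\}$ is then transverse to every face of $\Delta$. Thus
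$$P=\{x\in\Delta\mid z(x)=z_0\}$$
is a simple polytope of dimension $d=|\V|-r-1$. The union of faces $P\cap V$ is $N\times\{z_0\}$, which we identify with $N$.

Let $K$ be the complex of subsets $\kappa\subset\V$ for which $P\cap\{x_b=0\text{ for all }b\in\kappa\}$ is non-empty. The normal fan of $P$ is a spacelike fan on $K$ in $\R^{d,0}$. Lemma \ref{lem:right} gives a sequence of trisections $K=K_0,K_1,\dots,K_l$ and a right-angled fan $(v_a)$ on $K_l$, in a quadratic space $E'$ of index $d$.

Let $\phi_j:K_j\to K$ be the composition of the folds. For a simplex $\kappa$ of $K_j$, set $\tau(\kappa)=\V\setminus\phi_j(\kappa)$. In the cube with one coordinate for each vertex of $K_j$, define the subcomplex
$$Y_j=\big\{y\mid \supp y\in K_j\text{ and }\tau(\{a\mid y_a=1\})\in V\big\}.$$
Its vertices are the indicator vectors of the simplices $\kappa\in K_j$ with $\tau(\kappa)\in V$. Each such $\tau(\kappa)$ meets $N\times\{z_0\}$, so it is an interior simplex of $V$. The cubes of $Y_j$ are the intervals $[\kappa_1,\kappa_2]$ with $\kappa_1\subset\kappa_2\in K_j$ and $\tau(\kappa_1)\in V$. Since $\phi_j$ is a bijection from $\kappa$ to $\V\setminus\tau(\kappa)$, we obtain
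\begin{equation}\label{eq:join}
\lk_{Y_j}\kappa\cong\lk_{K_j}\kappa*\lk_V\tau(\kappa).
\end{equation}
This is a sphere of dimension $p-1$, so $Y_j$ is a closed $p$-manifold.

Send the vertex $\kappa$ of $Y_0$ to the barycenter of the face $P\cap\tau(\kappa)$, and extend linearly over chains of simplices. This identifies $Y_0$ with the barycentric subdivision of $P\cap V=N$. The set $\{y_b<1\}$ corresponds to the part of $N$ in the open star of $b$.

A fold induces a cubical map $Y_{j+1}\to Y_j$, which adds the coordinates of vertices having the same image. Let $f_2:Y_l\to Y_0=N$ be the composition of these maps.

\begin{lemma}\label{lem:degree}
Some component $Y$ of $Y_l$ can be oriented so that $f_2|_Y$ has degree one.
\end{lemma}

\begin{proof}
Suppose that $K_{j+1}$ comes from trisecting $ab$, and let $Z$ be an oriented component of $Y_j$. In a top cube $[\kappa_1,\kappa_2]$, the simplex $\kappa_2$ is maximal. Two top cubes of $Y_{j+1}$ with a common facet have the same image exactly when one has $\kappa_2\supset\{a',b'\}$ and the other does not. So the preimage of $Z$ is oriented by pulling back the orientation and reversing it on the cubes with $\kappa_2\supset\{a',b'\}$.

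If some top cube of $Z$ has $\kappa_2\not\supset\{a,b\}$, then it has exactly one preimage. The component containing that preimage has degree one over $Z$. Otherwise, renaming $b$ as $b'$ gives a section over $Z$, whose image is a component. The lemma follows by induction.
\end{proof}

\subsection{Removing the extra directions}

\begin{proof}[Proof of Theorem \ref{thm:cubical}]
Take $Y$ from Lemma \ref{lem:degree}, write $\phi=\phi_l$, and let $G=E'\oplus f_2^*E$. For $b\in\V$ put
$$t_b=\sum_{\phi(a)=b}y_a.$$
At most one term is non-zero at any point. The section $u_b$ is defined and parallel over $\{t_b<1\}$. Over $\{t_b>0\}$, let $v_b$ be $v_a$ for the unique $a\in\phi^{-1}(b)$ with $y_a>0$.

At any point, the sections $u_b$ which are defined belong to one simplex of $V$, and the sections $v_b$ which are defined belong to one simplex of $K_l$. Together they are therefore orthonormal. Lemma \ref{lem:bend} gives a flat bundle $E_Y=G'$ of index
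$$d+(p+r+1)-|\V|=p,$$
with $E_Y^+\sim f_2^*E^+\sim f_2^*TN$.

Over $\{0<y_a<1\}$, let $e_a$ be $v_a$ in the charts with $\phi(a)\notin I$, and $-u_{\phi(a)}$ in the charts with $\phi(a)\in I$. By the gluing rule, this is a parallel section of $E_Y$.

A vertex $\kappa$ lies in the chart $I=\phi(\kappa)$, where the fiber of $E_Y$ is $\kappa^\perp\oplus\tau(\kappa)^\perp$. The outgoing vector in direction $a$ is $v_a$ if $a\notin\kappa$, and $u_{\phi(a)}$ if $a\in\kappa$. By \eqref{eq:join}, these vectors form the join of the link of $\kappa$ in the fan $(v_a)$ with the fan \eqref{eq:V} at $\tau(\kappa)$. This join is a right-angled fan.
\end{proof}

\section{Pieces from arithmetic manifolds}

To make the fundamental group hyperbolic, we will replace cubes by hyperbolic manifolds with corners. These pieces are due to Charney and Davis \cite{CD}. Stably parallelizable pieces, and pieces with connected faces, were obtained by Bustamante, Reyes, and Riolo \cite{BRR}. We do not need the pieces to be symmetric, which allows a short proof.

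\begin{lemma}\label{lem:piece}
For each $D\geq2$ there are a compact stably parallelizable hyperbolic $D$-manifold $X$ with right-angled corners and a continuous map $h:X\to[0,1]^D$ with the following property. The faces of $X$ are the sets $X_c=h^{-1}(c)$, for the faces $c$ of the cube. Each $X_c$ is connected, orientable, totally geodesic, of dimension $\dim c$, and maps to $c$ with degree $\pm1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a torsion-free subgroup of finite index in the cocompact lattice defined by $x_1^2+\dots+x_D^2-\sqrt2x_0^2$ over $\Z[\sqrt2]$. Take it inside the congruence subgroup of level $3$, so that no element sends a basis vector to its negative. Passing to a further subgroup of finite index, we may assume that $\Gamma\backslash\HH^D$ is stably parallelizable \cite{Sullivan}, and that $\Gamma=\pi_1\mathcal C$ for a compact special cube complex $\mathcal C$. Fix a continuous equivariant map $\HH^D\to\widetilde{\mathcal C}$.

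The stabilizer $\Gamma_i$ of $\Pi_i=\{x_i=0\}$ acts cocompactly on $\Pi_i$, so it is quasiconvex. By \cite{Haglund,SW}, it acts cocompactly on a convex subcomplex $\widetilde{\mathcal B}_i$ containing the image of $\Pi_i$ and a fixed base vertex. Apply Theorem \ref{thm:HW} to the quotients $\Gamma_i\backslash\widetilde{\mathcal B}_i$, and let $\Gamma'$ be the resulting subgroup.

Since the elevations are embedded, an element $\gamma\in\Gamma'$ with $\gamma\widetilde{\mathcal B}_i\cap\widetilde{\mathcal B}_i\neq\emptyset$ lies in $\Gamma_i$. So $\Pi_i$ covers an embedded two-sided hypersurface $\Sigma_i$ of $\Gamma'\backslash\HH^D$.

Suppose that $\bigcap_{i\in J}\gamma_i\Pi_i\neq\emptyset$, with $\gamma_i\in\Gamma'$. Then $\bigcap_{i\in J}\gamma_i\widetilde{\mathcal B}_i$ is a component of the preimage of the intersection of the elevations. That intersection is connected, so this component is $\gamma\bigcap_{i\in J}\widetilde{\mathcal B}_i$ for some $\gamma\in\Gamma'$. Hence $\gamma_i\Pi_i=\gamma\Pi_i$ for all $i\in J$. It follows that the $\Sigma_i$ meet orthogonally, that all their intersections are connected, and that $\Sigma_1\cap\dots\cap\Sigma_D$ is one point.

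Cut along all the $\Sigma_i$ to obtain $X$. Choose $h_i:X\to[0,1]$ so that $h_i^{-1}(0)$ and $h_i^{-1}(1)$ are the two copies of $\Sigma_i$. For a vertex $c$ the set $X_c$ is a point, and for an edge it is an arc. In general every component of $X_c$ has non-empty boundary, and $\partial X_c$ is connected by induction when $\dim c\geq2$. So $X_c$ is connected. The degree on $X_c$ equals the degree on any of its facets, so it is $\pm1$.
\end{proof}

\section{Producing higher Teichm\"uller spaces}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $N$ be a closed connected oriented smooth manifold of dimension $p\geq2$. There are a closed connected oriented smooth aspherical $p$-manifold $M$ with Gromov hyperbolic fundamental group, an integer $q\geq1$, and a connected component $\mathcal T$ of $\Hom(\pi_1M,\PO(p,q+1))$ such that:
\begin{enumerate}
\item there is a map $f:M\to N$ of degree one with $f^*TN$ stably isomorphic to $TM$;
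\item every representation in $\mathcal T$ is $\HH^{p,q}$-convex cocompact, and hence discrete and faithful;
\item $\mathcal T$ contains uncountably many pairwise non-conjugate representations whose Zariski closure contains $\PO_0(p,q+1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem:flat} and Theorem \ref{thm:cubical} give a spacelike cubical $p$-manifold $Y$ and a map $f_1f_2:Y\to N$ of degree one with $E_Y^+\sim(f_1f_2)^*TN$.

For use in (3), we subdivide once. Choose a direction $i$ which occurs in $Y$. Replace $y_i$ by the two coordinates $\min(2y_i,1)$ and $\max(2y_i-1,0)$, and use the section $e=e_i$ for both. Then $H=\{y_i=1/2\}$ becomes a subcomplex. The fan at a new vertex is the join of $\{e,-e\}$ with the link of $e$ in an old fan, so $Y$ is still a spacelike cubical manifold. Write $Y\subset[0,1]^D$.

\smallskip
\textit{The manifold.} Take $h:X\to[0,1]^D$ from Lemma \ref{lem:piece}, and let $M=h^{-1}(Y)$. This is a connected piecewise hyperbolic space. Its link at an interior point of $X_c$ is the join of a round sphere with the all-right flag sphere $\lk_Yc$. So $M$ is a closed $p$-manifold, and it is locally $\mathrm{CAT}(-1)$ by Gromov's link condition, as in \cite{CD}. Hence $M$ is aspherical and $\pi_1M$ is hyperbolic and torsion-free.

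\smallskip
\textit{The flat bundle.} Let $F$ be the flat $\R^{D,1}$-bundle of the hyperbolic structure on $X$. It has a tautological section $s$ with $\langle s,s\rangle=-1$, and $F^+\cong TX$ is stably trivial. Along $h_i^{-1}\{0,1\}$ let $n_i$ be the unit normal, pointing inward where $h_i=0$ and outward where $h_i=1$. It is a parallel section of $F$.

For a cube $c$ of $Y$ with set of directions $\dir c$, define flat bundles over $X_c$ by
$$F_c=\{n_i\mid i\notin\dir c\}^\perp\subset F,\qquad c^\perp=\{e_i\mid i\in\dir c\}^\perp\subset h^*E_Y.$$
When $c\subset c'$, identify $F_c\oplus c^\perp$ with $F_{c'}\oplus(c')^\perp$ over $X_c$ by sending $e_i$ to $n_i$ for $i\in\dir c'\setminus\dir c$, and fixing $F_c\oplus(c')^\perp$. These parallel isometries compose correctly. They define a flat bundle $\widehat E$ on $M$, of which $s$ is a section.

To identify $\widehat E^+$, we give each face a collar. Let $\check M\subset M\times[0,1]^D$ consist of the pairs $(x,t)$ such that
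\begin{itemize}
\item $t_i=1$ whenever $0<h_i(x)<1$, and
\item the cube containing $h(x)$ with set of directions $\supp t$ lies in $Y$.
\end{itemize}
The fibers of $\check M\to M$ are cones on links, so this map is a homotopy equivalence \cite{Smale}. Over $\check M$, apply Lemma \ref{lem:bend} to $G=F\oplus h^*E_Y$, with $u_i=-n_i$ and $v_i=e_i$. The bundles $G_I$ are the bundles $F_c\oplus c^\perp$ with $\dir c=I$, and the two gluing rules agree. So $G'$ is the pullback of $\widehat E$. Thus $\widehat E$ has index $p$, and
$$\widehat E^+\sim h^*E_Y^+\sim f^*TN,\qquad\text{where }f=f_1f_2h.$$

\smallskip
\textit{The spacelike map.} Let $x$ be an interior point of $X_c$, and trivialize $\widehat E$ near $x$. The gluing sends the inward normals of $X_c$ in the adjacent faces to the outgoing vectors of $\lk_Yc$. By Lemma \ref{lem:link}, these form a spacelike fan in $c^\perp$. Call its image $C$. The cone $T_xX_c+C\subset s(x)^\perp$ is the graph of a strict contraction. The section $s$ identifies a neighborhood of $x$ with the image of a neighborhood of $0$ in this cone under
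$$\xi\longmapsto\frac{s(x)+\xi}{\sqrt{1-\langle\xi,\xi\rangle}}.$$
The derivative of this map at $0$ is the inclusion of $s(x)^\perp$. So \eqref{eq:spacelike} holds near $x$.

Let $W\subset\widehat E$ be the smallest parallel subbundle containing every $F_c$. Its fibers contain maximal positive subspaces, so $W^\perp$ is negative definite. Hence $W$ is non-degenerate of index $p$, and $W^+\cong\widehat E^+$. Add a trivial negative line $\R\omega$, write $\R^{p,q+1}$ for the fiber of $W\oplus\R\omega$, and let $\rho_0$ be its holonomy. Note that $q\geq1$.

The section $s$ takes values in $W$, so Lemma \ref{lem:smooth} applies to $\rho_0$. It gives a smooth structure on $M$ with $TM\sim f^*TN$. In particular $M$ is orientable, and by Lemma \ref{lem:piece} we may orient it so that $f$ has degree one. This proves (1).

By Theorem \ref{thm:BK}(2), the representation $\rho_0$ is $\HH^{p,q}$-convex cocompact. Let $\mathcal T$ be its connected component. Theorem \ref{thm:BK}(1) gives (2).

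\smallskip
\textit{Deformations.} The hypersurface $\Sigma=h^{-1}(H)$ divides $M$ into two sides. Along $\Sigma$, the section $e$ is a parallel unit section of $W$, normal to $\Sigma$ in each adjacent $p$-face. Bend $W\oplus\R\omega$ along $\Sigma$ by the boost of parameter $t$ in the plane of $e$ and $\omega$. The holonomies $\rho_t$ form a path in $\mathcal T$.

Fix $t\neq0$, and let $W_t$ be the smallest parallel subbundle of the bent bundle containing every $F_c$. Along $\Sigma$ it contains the normals from both sides, so it contains the plane of $e$ and $\omega$. It is therefore preserved by the boost, and it also defines a parallel subbundle for $t=0$. That subbundle contains $W$ and $\omega$. Hence $W_t$ is the whole bundle.

Let $\mathfrak g\subset\Lambda^2\R^{p,q+1}$ be the Lie algebra of the Zariski closure of $\rho_t(\pi_1M)$. Each lift of a face $X_c$ to $\widetilde M$ determines a subspace $F_c$ of $\R^{p,q+1}$. A $2$-face is an orientable hyperbolic surface with one boundary component and four right angles, so it has positive genus by Gauss--Bonnet. Its fundamental group acts on $F_c$ as a non-elementary Fuchsian group, and trivially on the orthogonal complement. Thus $\Lambda^2F_c\subset\mathfrak g$ for every lifted $2$-face.

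If $z$ is not null and $a,b\perp z$, then $[z\wedge a,z\wedge b]=\pm\langle z,z\rangle\,a\wedge b$. So if two subspaces $A_1$ and $A_2$ share a non-null vector, then $\Lambda^2A_1$ and $\Lambda^2A_2$ generate $\Lambda^2(A_1+A_2)$. Apply this first to the $2$-faces at a vertex of a lifted $p$-face, and then along chains of adjacent $p$-faces. The subspaces $F_c$ span $\R^{p,q+1}$, so $\mathfrak g=\mathfrak{so}(p,q+1)$.

Finally, suppose that the $\rho_t$ lay in countably many conjugacy classes. Each continuous function $t\mapsto\operatorname{tr}\rho_t(\gamma)$ would then take countably many values, and so be constant. This is impossible, because $\rho_0$ is reducible while $\rho_t$ is irreducible for $t\neq0$. This proves (3).
\end{proof}

\begin{remark}
If $N$ is not orientable, the same proof gives a stably tangential map of degree one modulo $2$. So every unoriented cobordism class of dimension at least two is realized as well.
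\end{remark}

\section{Further questions}

The integer $q$ in Theorem \ref{thm:main} depends on $N$, and the proof gives no useful bound on it. It cannot always be small. The flat bundle is the sum of $TM$, a trivial line, and a normal bundle of rank $q$. So the inverse of the total rational Pontryagin class of $M$ vanishes in degrees above $2q$. For $N=\mathbb{CP}^{2k}$ this forces $q\geq p/2$. It would be interesting to know whether $q$ can be bounded in terms of $p$ alone.

The construction also replaces the given manifold by a new one, so it does not decide whether a particular aspherical manifold occurs. A natural test case is a closed negatively curved Riemannian $p$-manifold with cubulated fundamental group. We do not know whether such a manifold always has a finite cover with an $\HH^{p,q}$-convex cocompact representation.

\end{document}
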